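# Wild automorphisms and periodic points in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** An automorphism of a projective variety is *wild* if all its orbits are Zariski dense. Reichstein, Rogalski and Zhang conjectured that only abelian varieties have wild automorphisms. We prove this in every dimension for non-uniruled varieties, and in every dimension for automorphisms of zero entropy. Along the way we show that every automorphism of positive entropy of a strict Calabi–Yau manifold has a periodic point.

## 1. Introduction

Varieties are irreducible and complex unless stated otherwise. An automorphism $f$ of a projective variety $X$ is **wild** if it preserves no nonempty proper closed subset. Reichstein, Rogalski and Zhang [RRZ] conjectured that $X$ is then an abelian variety.

Cantat, Paris-Romaskevich and Xie [CPX] end their classification of free actions on threefolds with the same question. They also ask whether an automorphism of positive entropy of a compact Kähler manifold can have all its orbits dense.

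**Previous results.** The conjecture was proved in dimension $\le2$ in [RRZ]. After work of Kirson, Oguiso and Zhang [OZ] proved it for threefolds that are not Calabi–Yau. They also showed that wild automorphisms have zero entropy in dimension $3$, and in dimension $4$ when $\kappa\ge0$. Jia and Wang [JW] extended these results to the Kähler case.

The abundance theorem announced in [OAI], combined with [OZ], reduces the non-uniruled case to Calabi–Yau manifolds of odd dimension. Semiampleness of nef line bundles on Calabi–Yau manifolds, which I recall being announced in the same series of manuscripts, would dispose of zero entropy on those manifolds, and hence of dimension three. Neither statement settles positive entropy on Calabi–Yau manifolds of dimension $\ge5$, or uniruled varieties of dimension $\ge4$. Neither is used below.

**Theorem A.** *Let $f$ be a wild automorphism of a projective variety $X$ of positive dimension. The following are equivalent:*

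1. *$X$ is an abelian variety;*
2. *$X$ is not uniruled;*
3. *$f$ has zero entropy.*

*In every case, the Albanese map of $X$ is a smooth surjection, with rationally connected fibres, onto an abelian variety of positive dimension.*

Let $d_k$ be the spectral radius of $f^*$ on $H^{k,k}(X)$. The entropy of $f$ is $\log\max_k d_k$ (Gromov, Yomdin).

**Theorem B.** *Let $f$ be an automorphism of positive entropy of a compact Kähler manifold $X$. Let $p$ and $q$ be the smallest and largest indices at which $d_k$ is maximal. If $H^0(X,\Omega^b_X)=0$ for every odd $b\le q-p$, then $f$ has a periodic point.*

Since $q-p\le\dim X-2$, this applies to every strict Calabi–Yau manifold. In odd dimension such a manifold has $\chi(\mathcal O_X)=0$, so the usual Lefschetz argument gives nothing.

**Corollary C.** *Let $X$ be a projective variety of positive dimension, $f$ an automorphism, and $L$ an $f$-ample line bundle. The twisted homogeneous coordinate ring $B(X,L,f)$ is projectively simple if and only if $X$ is an abelian variety and $f$ is wild.*

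This is the classification problem for which the conjecture was made. Wild automorphisms of abelian varieties are described in [RRZ, Theorem 0.2].

**Corollary D.** *Let $X$ be a compact Kähler manifold of any dimension with $c_1(X)=0$ in $H^2(X,\mathbb R)$.*

1. *Every automorphism of positive entropy preserves a nonempty proper analytic subset. In particular, its orbits are not all dense.*
2. *If a non-abelian free group acts freely on $X$ by automorphisms, then the torus factor of a Beauville–Bogomolov cover of $X$ has dimension at least $3$.*

Theorem A and [OZ, Theorem 1.2] also give the whole conjecture in dimension three. **I do not prove the whole conjecture in higher dimension.** What remains is exactly the case of positive entropy on a smooth family of rationally connected varieties over an abelian variety.

Section 2 proves Theorem B by Hodge theory. Sections 3–6 study invariant line bundles, and Section 7 completes the proofs. The idea in Section 5, comparing jets with a Frobenius determinant along a diagonal, is one that I recall from OpenAI's work on nonvanishing [OAI]. Here it is proved for any number of factors, which allows it to be used for families.

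## 2. Periodic points

Let $\mathcal K$ be a nonempty open convex cone in a finite-dimensional real vector space $V$. Let $M=\bigoplus_{i=0}^{\ell}M^i$ be a finite-dimensional graded $\operatorname{Sym}V$-module. Let $Q$ be a nondegenerate symmetric form on $M$ that pairs $M^i$ only with $M^{\ell-i}$, and for which the elements of $V$ are self-adjoint.

We call $M$ a *Lefschetz module of degree $\ell$* if, for all $\omega\in\mathcal K$ and $i\le\ell/2$:

- $\omega^{\ell-2i}:M^i\to M^{\ell-i}$ is bijective;
- $(-1)^iQ(x,\omega^{\ell-2i}x)$ is positive definite on $M^i\cap\ker\omega^{\ell-2i+1}$.

We use two known facts about an element $\theta\in\overline{\mathcal K}$.

**(L1)** The module $M/\ker\theta$, with the form $Q(x,\theta y)$, is a Lefschetz module of degree $\ell-1$. This is the descent lemma [CKS], [Cat].

**(L2)** For each $a\ge0$, the module
$$P_a=\ker\theta^{a+1}\big/\big(\ker\theta^a+\theta\ker\theta^{a+2}\big),$$
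with the form $Q(x,\theta^ay)$, is a Lefschetz module of degree $\ell-a$ [AHL, Corollary 1.11]. It is the space of generators of the Jordan strings of $\theta$ of length $a+1$.

An *automorphism* $g$ consists of a graded isometry of $M$ and a linear automorphism of $(V,\mathcal K)$ such that $g(vx)=g(v)g(x)$. Let $R=\bigoplus R^i$ be the image of $\operatorname{Sym}V$ in $\operatorname{End}M$.

**Proposition 2.1.** *Suppose that $g$ has an eigenvalue of modulus $r$ on $M^k$. Then there are $i,j\ge0$ with $M^{k-i}\ne0$ and $M^{k+j}\neq0$, and eigenvalues $\alpha$ of $g|R^i$ and $\beta$ of $g|R^j$, such that $r^2=|\alpha/\beta|$.*

*Proof.* Replace $V$ and $\mathcal K$ by their images in $\operatorname{End}M$, and use induction on $\dim V$. If $V=0$, then $M$ lies in the middle degree and $Q$ is definite. Hence $r=1$, and we take $i=j=0$.

Let $V\neq0$. The cone $\overline{\mathcal K}$ contains no line: if it contains $\pm\theta$, then (L1) holds for two opposite forms, so $\theta M=0$. By the Perron–Frobenius theorem for cones, there is a nonzero $\theta\in\overline{\mathcal K}$ with $g\theta=\lambda\theta$ and $\lambda>0$.

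The kernels and images of the powers of $\theta$ give a $g$-stable filtration of $M^k$. Its graded pieces are identified, through $\theta^s$, with the spaces $P_a^{k-s}$ for $0\le s\le a$. The map $g'=\lambda^{a/2}g$ is an isometry of $P_a$. So for some $a$ and $s$ we have $r=\lambda^{s-a/2}r'$, where $r'$ is the modulus of an eigenvalue of $g'$ on $P_a^{k-s}$.

Since $\theta$ kills $P_a$, the induction hypothesis applies to $P_a$. It gives $i',j',\alpha',\beta'$ with
$$r^2=\left|\frac{\lambda^s\alpha'}{\lambda^{a-s}\beta'}\right|.$$
Put $i=i'+s$ and $j=j'+a-s$.

If $u\in\operatorname{Sym}^{i'}V$ and $\theta^su$ kills $M$, then $uM\subset\ker\theta^a$, so $u$ kills $P_a$. Hence $\lambda^s\alpha'$ is an eigenvalue of $g$ on $\theta^sR^{i'}\subset R^i$. Likewise $\lambda^{a-s}\beta'$ is an eigenvalue on $R^j$.

Finally, $P_a^{k-s-i'}\neq0$ gives $M^{k-i}\neq0$. Multiplying $P_a^{k-s+j'}\ne0$ by $\theta^a$ gives $M^{k+j}\ne0$. ∎

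Let $f$ be an automorphism of a compact Kähler $n$-fold $X$, and let $r_{k,l}=r_{l,k}$ be its spectral radius on $H^{k,l}(X)$. The first assertion below also follows from Dinh's inequality $r_{k,l}^2\le d_kd_l$. The second is the improvement we need.

**Corollary 2.2.** *For $k\le l$,*
$$r_{k,l}^2\le\Big(\max_{i\le k}d_i\Big)\Big(\max_{j\ge l}d_j\Big).$$
*If $k\geq1$ and $H^{0,l-k}(X)=0$, the first maximum may be taken over $i\le k-1$.*

*Proof.* Put $b=l-k$ and $M^i=H^{i,i+b}(X)$, viewed as a real vector space. By the Hodge–Riemann relations, $M$ is a Lefschetz module of degree $n-b$ for the Kähler cone. The form is $Q(x,y)=\operatorname{Re}\big(c\int x\wedge\bar y\big)$, for a suitable fourth root of unity $c$.

Apply Proposition 2.1 to $f^*$. As $R^i$ is a subquotient of $H^{i,i}(X,\mathbb R)$, we have $|\alpha|\le d_i$. Poincaré duality gives $|\beta|^{-1}\le d_{n-j}$. The condition $M^{k+j}\ne0$ gives $n-j\ge l$. The condition $M^{k-i}\ne0$ gives $i\le k$, and it gives $i\le k-1$ if $M^0=0$. ∎

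*Proof of Theorem B.* Positive entropy gives $p\geq1$. If $f$ has no periodic point, the holomorphic Lefschetz formula for $\Omega^p_X$ gives
$$\sum_l(-1)^l\operatorname{tr}\big((f^N)^*\,|\,H^{p,l}(X)\big)=0\qquad(N\ge1).$$
So every eigenvalue occurs equally often for even $l$ and for odd $l$. There is an eigenvalue of modulus $d_p$ on $H^{p,p}$, so $r_{p,l}\ge d_p$ for some $l\not\equiv p\pmod 2$.

The first assertion of Corollary 2.2 excludes $l<p$ and $l>q$. The second excludes $p<l\le q$. ∎

## 3. Equivariant fibrations

Let $f$ be a wild automorphism of $X$. Then $X$ is smooth, and all positive powers of $f$ are wild.

An *equivariant fibration* is a surjective morphism $\pi:X\to Y$ with connected fibres onto a normal projective variety, such that $f$ descends to an automorphism $f_Y$. Then $f_Y$ is wild, and $Y$ and $\pi$ are smooth [OZ, Lemma 2.5].

Every $f$-invariant foliation with algebraic leaves comes from an equivariant fibration (compare [OZ, Lemma 2.8]). Indeed, let $Y$ be the normalized closure of the family of general leaf closures in the Chow variety. The universal cycle maps to $X$ birationally and equivariantly. The locus over which this map is not an isomorphism is invariant, hence empty.

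Given $\pi$, let $F$ be its geometric generic fibre, defined over $\Bbbk=\overline{\mathbb C(Y)}$. The field $\Bbbk$ is abstractly isomorphic to $\mathbb C$, and $F$ is abstractly isomorphic to a very general closed fibre.

Let $\mathcal G$ be the group of semilinear automorphisms of $F$ generated by $\operatorname{Gal}(\Bbbk/\mathbb C(Y))$ and a lift of $f$. On $F$, *invariant* means $\mathcal G$-invariant. By Galois descent:

**(W1)** $F$ has no nonempty proper invariant closed subset.

Call $\pi$ *minimal* if its fibres have the least possible positive dimension. Such a $\pi$ exists when $\dim X>0$, since $Y$ may be a point.

**(W2)** If $\pi$ is minimal, the only invariant foliations on $F$ with algebraic leaves are $0$ and $T_F$.

We also use the following observation. In a flat family of polarized varieties over $Y$, isomorphism classes are constructible. If $f_Y$ preserves each class, then each class is dense, so there is only one.

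**Lemma 3.1.** *Let $\pi:X\to Y$ be an equivariant fibration with $\dim F>0$.*

1. *If $L$ is a line bundle on $X$ and $L|_F$ is invariant and big, then $L$ is $\pi$-ample. Moreover, there is a $\pi$-ample $L'$ with $f^*L'\simeq L'$.*
2. *$K_F$ is not big.*
3. *If $L$ as in (1) exists and $Y$ is an abelian variety of positive dimension, then $X$ has an equivariant fibration whose geometric generic fibre is an abelian variety of positive dimension.*

*Proof.* (1) We have $f^*L\simeq L\otimes\pi^*M$ for some $M$. Replace $L$ by a large multiple. By wildness, $E=\pi_*L$ is locally free and the relative base locus of $L$ is empty. For the same reason, the generically finite map $X\to\mathbb P(E)$ has no positive-dimensional fibre. So $L$ is $\pi$-ample. Take $L'=L^{\operatorname{rk}E}\otimes\pi^*(\det E)^{-1}$.

(2) Otherwise, by (1), the fibres are canonically polarized. By the observation they are all isomorphic to one variety $F_0$. Since $\operatorname{Aut}F_0$ is finite, we obtain a nonconstant $f$-invariant morphism $X\to F_0/\operatorname{Aut}F_0$. This contradicts wildness.

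(3) Let $u$ be the linear part of $f_Y$. As $f_Y$ has no fixed point, $A=\ker(u-1)^0$ is nonzero. We have $f_Y(y+t)=f_Y(y)+t$ for $t\in A$.

For $y\in Y$, consider $X_y=\pi^{-1}(y+A)$ with the map $\pi-y:X_y\to A$. Polarize it by $L'$ plus the pullback of a fixed sufficiently ample divisor on $A$. Then $f$ identifies the polarized $A$-schemes $X_y$ and $X_{f_Y(y)}$. By the observation, all the $X_y$ are isomorphic over $A$.

Comparing $y$ with $y+t$, we see that every translation of $A$ lifts to an automorphism of $X_y$ fixing an ample numerical class. The group of such automorphisms is of finite type. Hence $\operatorname{Aut}^0(X_y)$ is not affine.

Let $F'$ be the geometric generic fibre of $X\to Y/A$. By Rosenlicht's decomposition, the largest anti-affine subgroup of $\operatorname{Aut}^0(F')$ is nontrivial, connected and commutative. It is canonical, so by (W1) all its orbits have the same dimension. They are therefore closed, hence abelian varieties. They form an invariant foliation, which gives the required fibration. ∎

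## 4. Multiplicities at generic points

This section adapts the differentiation method of Ein–Küchle–Lazarsfeld [EKL]. The resulting fibrations are in the spirit of those of Nakamaye and Hwang–Keum.

Let $Z$ be a smooth projective variety of positive dimension over $\Bbbk$, and let $H$ be a big $\mathbb Q$-divisor. A *relation* is an irreducible closed subset $R\subset Z\times Z$ containing the diagonal $\Delta$. Write $R_z=\{y:(z,y)\in R\}$.

Choose a generic point $(z,z')$ of $R$ with values in a universal domain over $\Bbbk$, and set
$$\delta_H(R)=\sup_D\,(\operatorname{mult}_zD-\operatorname{mult}_{z'}D).$$
Here $D\sim_{\mathbb Q}H$ ranges over effective $\mathbb Q$-divisors defined over that domain. Put
$$w(H)=\delta_H(Z\times Z),\qquad \varepsilon(H)=\inf_{R\neq\Delta}\delta_H(R).$$

The sections of $kH$ of order $\ge a$ at $z$ have a basis defined over $\Bbbk(z)$. They therefore have order $\ge a-k\delta_H(R)$ at every point of $R_z$. It follows that $\delta_H(R)$ increases with $R$. It also follows that $w(H)=\sup_D\operatorname{mult}_zD$, so $\operatorname{vol}(H)\le w(H)^{\dim Z}$ by counting jets.

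Write $H'\le CH$ if $CH-H'$ is $\mathbb Q$-linearly equivalent to an effective divisor. Then $\delta_{H'}\le C\delta_H$, since a divisor defined over $\Bbbk$ contains neither $z$ nor $z'$. Comparison with a very ample divisor shows that $\varepsilon(H)>0$.

**Lemma 4.1.** *If $0<\tau<\varepsilon(H)$, then for all sufficiently divisible $k$, the system $|kH|$ separates jets of order $k\tau/2$ at a general point.*

*Proof.* Let $z$ be generic. Let $B_z$ be the common zero set, over all $k$, of the sections of $kH$ of order $>k\tau$ at $z$. Suppose that $B_z$ has a positive-dimensional component through $z$. This component defines a relation $R\ne\Delta$.

Let $s$ be a section of $kH$ over $\Bbbk(z)$, of order $a$ at $z$. Its derivatives of order $<a-k\tau$ in the parameter $z$ have order $>k\tau$ at $z$, so they vanish on $R$. Since $R$ dominates both factors, $s$ has order $\ge a-k\tau$ along $R_z$, by generic smoothness [EKL, §2]. Thus $\delta_H(R)\le\tau$, a contradiction.

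So for some $k_1$, the base ideal $\mathfrak b$ of the sections of $k_1H$ of order $>k_1\tau$ has an isolated zero at $z$. Choose $k_2$, and an effective divisor $E$ over $\Bbbk$, such that $k_2H-K_Z-E$ is integral and ample. We have
$$\mathcal J(\mathfrak b^l)\subset\mathfrak m_z^{\lceil lk_1\tau\rceil-\dim Z+1}.$$
Nadel vanishing shows that $(lk_1+k_2)H-E$ separates jets of order $lk_1\tau-\dim Z$ at $z$. Take $l$ large, and then take products of sections. ∎

Fix a nonprincipal ultrafilter on $\mathbb N$. Assertions about sequences are meant for almost all indices, and limits are taken along the ultrafilter. Given big divisors $H_j$ and numbers $r_j>0$, call a sequence of relations $R_j$ *small* if $\delta_{H_j}(R_j)=O(r_j)$.

**Lemma 4.2.** *There is a small sequence that contains every other small sequence. Its members are the closures of the equivalence relations of rational fibrations of $Z$.*

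*Proof.* Let $R,R'$ be relations, and let $z$ be generic. Choose any component $W$ of $\{x:(x,z)\in R\}$ and any component $W'$ of $R'_z$. Both contain $z$, because the components of each of these sets are conjugate over $\Bbbk(z)$. So the closure of $W\times W'$ over $\Bbbk$ is a relation $R''$ containing $R$ and $R'$. Comparing multiplicities through $z$ gives
$$\delta_H(R'')\le\delta_H(R)+\delta_H(R').$$
Hence a small sequence of maximal dimension contains every small sequence.

Let $R$ be a member of it. Taking $R'=R$, we see that all the products $W\times W'$ lie in $R$. So $R_z\subset R_x$ for generic $(x,z)\in R$. These two sets are equidimensional and conjugate over $\Bbbk$, hence equal. Therefore the rational map $z\mapsto[R_z]$ to the Chow variety has general fibre $R_z$. This fibre is smooth at $z$ and all its components contain $z$, so it is irreducible. ∎

## 5. A Frobenius estimate

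In this section $F$ is any smooth projective variety of dimension $d\ge1$ over $\Bbbk$, and $P$ is any line bundle on it. Put $P^\circ=\operatorname{Spec}_F\bigoplus_{a\in\mathbb Z}P^a$. For $m\ge2$, let
$$Z_m=\mathbb P_{F^m}\Big(\bigoplus_i\mathrm{pr}_i^*P\Big),\qquad N=\dim Z_m=md+m-1.$$
Let $\Sigma$ be the sum of the $m$ coordinate hyperplane subbundles. Its complement is $(P^\circ)^m/\mathbb G_m$. For a big $\mathbb Q$-divisor $H$ on $F$, put $H^{[m]}=\Sigma+\sum_i\mathrm{pr}_i^*H$. This divisor is big, and
$$H^0(Z_m,kH^{[m]})=\bigoplus_{a_i\ge-k,\ \sum a_i=0}\ \bigotimes_{i=1}^mH^0(F,kH+a_iP).\tag{1}$$

**Proposition 5.1.** *Let $H=K_F+B$ be big, with $B$ an ample $\mathbb Q$-divisor. Put $\eta=1/(30md)$. If $w(H)<\eta$, then*
$$\varepsilon(H^{[m]})\le4N\,w(H)/\eta.$$

*Proof.* Suppose not. Choose a rational $t\ge1$ with $t\,w(H)<\eta$ and $t\,\varepsilon(H^{[m]})>4N$. Put $G=tH$.

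**Step 1: choices in characteristic zero.**

(a) By Lemma 4.1, some $ktH^{[m]}$ separates jets of order $2Nk$ at a point $z\notin\Sigma$. We may assume that $kt$ and $kG$ are integral.

(b) Blow up a very general point $x\in F$, with exceptional divisor $E_x$. Since $w(G)<\eta$, the class $G-\eta E_x$ is not pseudoeffective. By [BDPP], there is a complete intersection $\gamma$ of ample divisors on a higher birational model such that
$$0<G\cdot\gamma<\eta\,E_x\cdot\gamma.$$
Note that $K_F\cdot\gamma\le H\cdot\gamma\le G\cdot\gamma$.

(c) By [BCHM], $K_F+B$ has a canonical model. On a common resolution $\mu:\tilde F\to F$ we have $K_{\tilde F}+\mu^*B\sim_{\mathbb Q}M_0+E_0$. Here $M_0$ is semiample, $M_0^d=\operatorname{vol}H$, and $E_0\cdot M_0^{d-1}=0$. Choose an ample $\mathbb Q$-divisor $M$ so close to $M_0$ that
$$(K_{\tilde F}+\mu^*B)\cdot M^{d-1}\le2M^d,\qquad M^d\le2\operatorname{vol}H.$$

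Campana and Păun [CP, Theorem 1.3] prove that, for a log smooth pair with pseudoeffective log canonical class, all quotients of the orbifold cotangent bundle have nonnegative degree on movable classes. Apply this to a general boundary in the class of $\mu^*B$. It follows that every subsheaf of $\Omega_{\tilde F}$ has degree at most $2M^d$ on $M^{d-1}$.

By the restriction theorem of Mehta–Ramanathan and Flenner, we can choose a very ample $S=lM$ and a smooth flag
$$\tilde F=Y_0\supset Y_1\supset\dots\supset Y_{d-1}=C,$$
cut out by members of $|S|$, such that $\mu_{\max}(\mu^*\Omega_F|_C)\le2M\cdot C$. Hence the $\mathbb Q$-twisted bundle $\mu^*T_F|_C\langle3M\rangle$ is ample.

Spread out these finitely many data, and reduce them to an algebraically closed field of large characteristic $p$. Jet separation, ampleness and intersection numbers are preserved. We keep the same notation.

Let $\Phi$ be the absolute Frobenius of $F$, and put
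$$\mathcal L=\mathcal O(\lfloor p/k\rfloor kG),\qquad\mathcal E=\Phi_*\mathcal L,\qquad\rho=p^{md}.$$
The bundle $\mathcal E$ has rank $p^d$. By the canonical filtration [Sun], $\Phi^*\mathcal E$ has a filtration whose graded pieces are subbundles of $\mathcal L\otimes\Omega_F^{\otimes i}$, with $i\le d(p-1)$. Moreover,
$$c_1(\mathcal E)\equiv p^d\Big(\frac{\mathcal L}p+\frac{p-1}{2p}K_F\Big).\tag{2}$$

**Step 2: $h^0(F,\mathcal E^{\otimes m})\le\rho/2$ for large $p$.**

By the projection formula, this number equals $h^0(F,\mathcal V)$, where $\mathcal V=\mathcal L\otimes(\Phi^*\mathcal E)^{\otimes(m-1)}$.

Tensor products of nef bundles on a curve are nef in every characteristic. Also $G\cdot C\le2tM\cdot C$. Therefore
$$\mu_{\max}(\mu^*\mathcal V|_C)\le\big(2mpt+3(m-1)dp\big)M\cdot C\le a\,S^d,\qquad a=\frac{5mdpt}{l}.$$
So $\mu^*\mathcal V(-bS)|_C$ has no section if $b>a$. For $0\le b\le a$ it has at most $\operatorname{rk}\mathcal V\cdot(aS^d+1)$ independent sections.

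Filter sections by their successive orders of vanishing along the flag. This gives
$$h^0(F,\mathcal V)\le p^{(m-1)d}(a+1)^{d-1}(aS^d+1)=\rho\big((5mdt)^dM^d+o(1)\big)$$
as $p\to\infty$. Finally, $(5mdt)^dM^d\le2(5md\eta)^d\le1/3$.

**Step 3: a determinant.**

By (a), products of $\lfloor p/k\rfloor$ sections separate jets of order $Np$ at $z$. So they span $\mathcal O_z/\mathfrak m_z^{[p]}$, where $\mathfrak m_z^{[p]}$ is the ideal generated by $p$-th powers.

Let $y\in F^m$ be the image of $z$. In torus coordinates equal to $1$ at $z$,
$$\mathcal O_z/\mathfrak m_z^{[p]}=(\mathcal O_y/\mathfrak m_y^{[p]})[\lambda_1,\dots,\lambda_{m-1}]/(\lambda_i^p-1).$$
This ring is graded by the weights $(a_i)$ of (1), taken modulo $p$. Looking at degree zero, we find that the spaces
$$\bigotimes_iH^0(\mathcal L\otimes P^{pa_i})=\bigotimes_iH^0(\mathcal E\otimes P^{a_i}),\qquad\sum a_i=0,$$
together span the fibre of $\mathcal E^{\boxtimes m}$ at $y$. Choosing $\rho$ such sections, we obtain a generically bijective map on $F^m$,
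$$\varphi:\ \bigoplus_{\nu=1}^{\rho}P^{-a_{\nu1}}\boxtimes\dots\boxtimes P^{-a_{\nu m}}\longrightarrow\mathcal E^{\boxtimes m},\qquad\sum_ia_{\nu i}=0.$$

On the small diagonal, the source of $\varphi$ is trivial and its target is $\mathcal E^{\otimes m}$. By Step 2, $\varphi$ has rank at most $\rho/2$ at each point of the small diagonal. Hence
$$\operatorname{ord}_{(x,\dots,x)}\det\varphi\ge\rho/2.\tag{3}$$

On the other hand, $\det\varphi$ is a nonzero section of $D_1\boxtimes\dots\boxtimes D_m$, where
$$D_i=p^{(m-1)d}c_1(\mathcal E)+b_iP,\qquad\sum b_i=0.$$
A nonzero section of $D_i$ has order at most $D_i\cdot\gamma/(E_x\cdot\gamma)$ at $x$. Choose bases of the spaces $H^0(D_i)$ with linearly independent initial forms at $x$. Using (2) and (b), we get
$$\operatorname{ord}_{(x,\dots,x)}\det\varphi\le\frac{\sum_iD_i\cdot\gamma}{E_x\cdot\gamma}\le\tfrac32m\rho\eta<\rho/2.$$
This contradicts (3). ∎

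## 6. Invariant line bundles

**Proposition 6.1.** *Let $f$ be wild, and let $F$ be the geometric generic fibre of a minimal equivariant fibration. Let $L$ and $P$ be invariant line bundles on $F$, with $L$ nef. Put $D=K_F+L$, and suppose that $D+P$ and $D-P$ are pseudoeffective. Then $D$ is big, or $P$ is torsion, or $F$ is homogeneous.*

*Proof.* Suppose that $D$ is not big. Let $A$ be the restriction of an ample divisor on $X$, and put $H_j=D+A/j$. These divisors are big, and $\operatorname{vol}H_j\to0$. Put $r_j=\varepsilon(H_j)$ and $d=\dim F$. "Small" always refers to this sequence $r_j$.

There is a constant $C\geq1$ such that $g^*H_j\le CH_j$ for all $j$, whenever $g$ is a Galois element, the chosen lift of $f$, or its inverse. These elements lift to $Z_m$, where $g^*H_j^{[m]}\le CH_j^{[m]}$. They therefore send small sequences to small sequences, even when $g$ varies with $j$. So the maximal small sequences of Lemma 4.2 are invariant.

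**Step 1: $r_j\to0$ and $w(H_j)=O(r_j)$.**

By Lemma 4.1, sufficiently divisible multiples $kH_j$ separate jets of order $kr_j/4$. So $\operatorname{vol}H_j\ge(r_j/4)^d$, and $r_j\to0$.

By the definition of $r_j$, the maximal small relation on $F$ is not $\Delta$. By (W2), it is $F\times F$. This says that $w(H_j)=O(r_j)$.

**Step 2: compatible foliations on the $Z_m$.**

Let $R_m$ be the maximal small relation on $Z_m$ for $H_j^{[m]}$. We now suppress $j$. By Step 1 and Proposition 5.1, $R_m\ne\Delta$ for every $m\ge2$.

By maximality, $R_m$ is preserved by $\mathbb G_m^m$ and by permutations of the factors. Each forgetful map $Z_{m+1}\dashrightarrow Z_m$ sends $R_{m+1}$ into $R_m$. Indeed, by (1), we can pull back a section of $kH^{[m]}$ and multiply it by a fixed section of $kH$ on the forgotten factor. So taking the image of a relation does not increase $\delta$.

Let $\mathcal A=T_{P^\circ}/\mathbb G_m$ be the Atiyah bundle, with Euler field $e$:
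$$0\to\mathcal O_F\,e\to\mathcal A\to T_F\to0.$$
Pull back the foliation of $R_m$ to $(P^\circ)^m$. For general $x\in F^m$, it defines a subspace
$$U_m(x)\subset\mathcal A_{x_1}\oplus\dots\oplus\mathcal A_{x_m}.$$
These subspaces are invariant and symmetric, contain $(e,\dots,e)$, and have dimension at least $2$. Forgetting a coordinate sends $U_{m+1}$ into $U_m$.

**Step 3: $(e,0,\dots,0)\notin U_m$.**

Otherwise, by symmetry, the leaf through a generic point $z$ contains its whole fibre over $x\in F^m$. Write $\delta(R_m)\le C'r$.

A section of $kH^{[m]}$ of order $\ge k(C'+1)r$ at $z$ then has order $\ge kr$ along that fibre. So each of its components in (1) has order $\ge kr$ at $x$. Let $J$ be the linear map that records the jets of order $<kr$ at $x$ of all the components. We conclude that
$$\operatorname{rk}J\le\big(k(C'+1)r+1\big)^{md+m-1}.$$

Now take $k$ large and divisible. For $|a|\le k/2$, the divisor $\frac k2H+aP$ is the sum of $\frac{k}{2j}A$ and a pseudoeffective Cartier divisor. So it has a nonzero section, by the standard uniform nonvanishing consequence of Nadel's theorem. Also, $\frac k2H$ separates jets of order $kr/8$.

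Hence each summand of (1) with all $|a_i|\le k/2$ separates jets of order $kr/8$ at $x$. This gives
$$\operatorname{rk}J\ge c\,k^{m-1}(kr)^{md},\qquad c=c(m,d)>0.$$
Letting $k\to\infty$ bounds $r=r_j$ from below, independently of $j$. This contradicts Step 1.

**Step 4: letting $m$ grow.**

Put
$$\mathcal N_m(x)=\{v\in\mathcal A_{x_1}:(v,0,\dots,0)\in U_m(x)\}.$$
For each $m$, the dimensions of $U_m$ and $\mathcal N_m$ are constant for almost all $j$. Once these dimensions are known, only finitely many values of $m$ are used below, so we may fix one suitable $j$.

Forgetting any coordinate other than the first gives $\mathcal N_{m+1}\subset\mathcal N_m$. For large $m$ these inclusions are equalities. So $\mathcal N_m(x)$ depends only on $x_1$, and defines an invariant rational subbundle $\mathcal N\subset\mathcal A$. By Step 3, $e\notin\mathcal N$.

On $P^\circ$, the subbundle $\mathcal N$ is a foliation with algebraic leaves. They are the intersections of the leaves of $U_m$ with a general slice $P^\circ\times\{\mathrm{pt}\}$.

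*Case 1: $\mathcal N\ne0$.* Its image in $T_F$ is a nonzero invariant foliation with algebraic leaves. By (W2), this image is $T_F$. So $\mathcal N$ is a rational connection on $P^\circ$. By (W1), the connection is regular.

A general leaf is an algebraic horizontal multisection. Its norm is a horizontal rational section of a nonzero power of $P$. Such a section has neither zeros nor poles, so $P$ is torsion.

*Case 2: $\mathcal N=0$.* For large $m$, the forgetful maps $U_{m+1}\to U_m$ are injective. For all still larger $m$, they are bijective. Fix such an $m$ and a general $y\in F^m$.

Each $u\in U_m(y)$ determines a rational section $\xi_u$ of $\mathcal A$ by the condition
$$(u,\xi_u(x))\in U_{m+1}(y,x).$$
Let $\mathfrak g_y$ be the space of these sections. Adding a general point to $y$ does not change $\mathfrak g_y$, because the forgetful maps are compatible bijections. So $\mathfrak g=\mathfrak g_y$ is independent of $y$, and hence invariant.

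By (W1), the finite-dimensional space $\mathfrak g$ has no poles. Since $U_{2m}(y,x)$ maps bijectively to both $U_m(y)$ and $U_m(x)$, we have
$$U_m(x)=\{(\xi(x_1),\dots,\xi(x_m)):\xi\in\mathfrak g\}.$$
So $h^0(F,\mathcal A)\ge2$, and therefore $H^0(F,T_F)\ne0$.

By (W2), $\operatorname{Aut}^0(F)$ has an open orbit. By (W1), that orbit is $F$. ∎

## 7. Proofs of Theorem A and the corollaries

We use one standard construction. Suppose that $f^*$ is unipotent on $\operatorname{NS}(X)_{\mathbb Q}$. Suppose also that numerical and linear equivalence coincide on $F$, as they do when $F$ is simply connected.

Let $A$ be ample on $X$. Let $s$ be maximal such that
$$P=(f^*-1)^sA\tag{4}$$
is nontrivial on $F$. Then $P|_F$ is invariant and numerically nonzero. It is nef, because it is the limit of the classes $s!\,k^{-s}(f^k)^*A|_F$.

### Proof of Theorem A

Condition (1) clearly implies (2). It implies (3) by [RRZ, Theorem 0.2].

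**(2) implies (1).** We use induction on $\dim X$. Let $\pi:X\to Y$ be minimal.

The fibre $F$ is not uniruled, so $K_F$ is pseudoeffective [BDPP]. Apply Proposition 6.1 with $L=0$ and $P=K_F$. By Lemma 3.1, $K_F$ is not big. A non-uniruled homogeneous projective variety is abelian. So in every case $K_F$ is torsion, and $aK_X\sim\pi^*M$ for some $a>0$ and some pseudoeffective $M$.

We claim that $Y$ is not uniruled. Otherwise, take a free rational curve $\nu:\mathbb P^1\to Y$, and put $X'=X\times_Y\mathbb P^1$. Then $aK_{X'}$ is pulled back from a divisor on $\mathbb P^1$ of degree
$$\deg\nu^*M+a(-\deg\nu^*K_Y-2)\ge0.$$
So $\kappa(X')\ge0$. By Viehweg–Zuo [VZ, Theorem 0.2], a surjection from such a manifold to $\mathbb P^1$ has at least three singular fibres. But $X'\to\mathbb P^1$ is smooth. This proves the claim.

By induction, $Y$ is an abelian variety, possibly a point. Subadditivity over abelian varieties [CaP] gives $\kappa(X)\ge\kappa(F)=0$.

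By [OZ, Proposition 2.6], $X$ then has a finite étale cover which is a product of an abelian variety and strict Calabi–Yau manifolds. A power of $f$ lifts to it and acts wildly on each factor.

Suppose that there is a Calabi–Yau factor $W$. By Theorem B, its wild automorphism has zero entropy. After taking a power, we may assume that it is unipotent on $\operatorname{NS}(W)_{\mathbb Q}$.

The argument above, applied to $W$, shows that a minimal fibration of $W$ has an abelian base. Since $W$ is simply connected, that base is a point. Take $P$ as in (4), and apply Proposition 6.1 with $L=D=P$. The manifold $W$ is not homogeneous and $P$ is not torsion, so $P$ is big.

By Lemma 3.1, the automorphism fixes an ample class. Since $H^0(W,T_W)=0$, it has finite order. This contradicts wildness.

So $X$ is an étale quotient of an abelian variety. Such a variety with a wild automorphism is abelian [OZ, Proposition 2.13].

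**(3) implies (1).** We again use induction on $\dim X$. Replace $f$ by a power that is unipotent on $\operatorname{NS}(X)_{\mathbb Q}$. Zero entropy passes to quotients. So every equivariant fibration with positive-dimensional fibres has an abelian base.

By the previous implication, it suffices to derive a contradiction when $X$ is uniruled. Let $\pi:X\to Y$ be minimal. Then $F$ is uniruled. Its maximal rationally connected fibration is invariant, so $F$ is rationally connected by (W2). Also $\dim Y>0$, since every automorphism of a rationally connected manifold has a fixed point.

Take $P$ as in (4), and let $d=\dim F$. We claim that $K_F+2dP$ is pseudoeffective. Otherwise [BDPP] gives a covering family of curves $C$ with $-K_F\cdot C>2d\,P\cdot C$. By the Miyaoka–Mori theorem [Kol, II.5.8], a general point of $F$ then lies on a rational curve $\Gamma$ with
$$P\cdot\Gamma\le2d\,\frac{P\cdot C}{-K_F\cdot C}<1.$$
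So $P\cdot\Gamma=0$, and the nef reduction [B+] of $P|_F$ has positive-dimensional fibres. It is invariant, hence constant by (W2). This gives $P|_F\equiv0$, a contradiction.

Now apply Proposition 6.1 with $L=(2d+1)P$. Either $K_F+L$ is big, or $F$ is homogeneous. In the second case $F$ is a flag variety, so $-K_F$ is ample.

In both cases Lemma 3.1(3) applies. It gives an equivariant fibration whose generic fibre is an abelian variety of positive dimension. Its base is abelian too, so $X$ is not uniruled. This is the required contradiction.

**The last assertion.** The maximal rationally connected fibration of $X$ is invariant, so it is a smooth equivariant fibration. Its base is not uniruled (Graber–Harris–Starr), hence is abelian. The base is not a point, because $f$ has no fixed point. Since the fibres are rationally connected, this fibration is the Albanese map. ∎

### Proof of Corollary C

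The ring is projectively simple if and only if $f$ is wild [RRZ, Proposition 0.1]. By Keeler's theorem [Ke], the existence of an $f$-ample line bundle forces zero entropy. Apply Theorem A. ∎

### Proof of Corollary D

Let $T\times\prod Y_i\to X$ be a Beauville–Bogomolov cover, where $T$ is a torus and each $Y_i$ is strict Calabi–Yau or irreducible symplectic. Automorphisms of the cover act factorwise, up to a permutation of the $Y_i$ [Be]. Theorem B applies to every $Y_i$.

(1) A power of $f$ lifts, preserves the factors, and has positive entropy on one of them. If that factor is some $Y_i$, it contains a periodic orbit.

If that factor is $T$, let $u$ be the linear part of the lift. For sufficiently divisible $a$, the quotient of $T$ by the connected kernel of $(u^a-1)^a$ is a nonzero torus on which $u-1$ is surjective. This quotient has a fixed point.

In both cases we obtain a nonempty proper periodic analytic subset of the cover, and hence an invariant one in $X$.

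(2) A finite-index subgroup $\Gamma$ of the free group lifts to the cover, preserves the factors, and acts freely. A nontrivial normal subgroup of a non-abelian free group is again non-abelian free. So, by passing to kernels, we may assume that $\Gamma$ acts either trivially or faithfully on each factor. We may also assume that its Zariski closure $G$, acting on the cohomology of the factors, is connected.

Suppose that $\Gamma$ is faithful on $Y_i$. Then it is faithful on $H^*(Y_i)$, since $\operatorname{Aut}(Y_i)$ acts there with finite kernel. The elements $g$ of zero entropy on $Y_i$ have $g^a$ unipotent on $H^*(Y_i)$, for one fixed $a$. This is a proper closed condition on $G$, because a unipotent group contains no non-abelian free group.

By Theorem B, a Zariski-dense set of elements of $\Gamma$ therefore have periodic points on $\prod Y_i$. The nontrivial ones have no fixed point on $T$, so their linear parts $u$ satisfy $\det(u-1)=0$. By density, this equation holds on all of $\Gamma$.

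If $\dim T\le2$, it forces the image of $\Gamma$ in $\operatorname{Aut}(T)$ to be solvable, as in [CPX, Lemma 1.1]. The action on $T$ is then trivial. So some nontrivial element of $\Gamma$ has a fixed point on the cover, a contradiction. ∎
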